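\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\def\ve{\varepsilon}
\def\R{\mathbb R}
\def\M{\mathbf M}
\def\G{\mathbf G}
\def\LL{\mathbf L}
\def\PP{\mathbf P}
\def\F{\mathcal F}
\def\K{\mathcal K}
\def\T{\mathcal T}
\def\D{\mathcal D}
\def\Y{\mathcal Y}
\def\Err{\mathcal R}
\def\g{\mathfrak g}
\def\e{\mathfrak e}
\def\rr{\mathfrak r}
\def\bb{\mathfrak b}
\def\la{\langle}
\def\ra{\rangle}
\newcommand{\step}[2]{\medskip\noindent{\it\underline{Step #1}. #2}}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}
\title{\bf Stability of BV Euler flows under large perturbations
in the hydrodynamic limit of the Boltzmann equation}
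\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider solutions of the one-dimensional hard sphere Boltzmann equation whose mass, energy and entropy densities are bounded, and whose mass density is bounded below, uniformly in the Knudsen number. We prove that every entropy solution of the full Euler system with small total variation is unique and H\"older stable among the hydrodynamic limits of such solutions. The Euler flow may contain infinitely many interacting shocks, rarefaction waves, contact discontinuities and vortex sheets. The kinetic solutions need not be close to equilibrium, smooth, or of bounded variation. In particular, generic Riemann solutions with weak shocks are time-asymptotically stable, on the self-similar scale, under large perturbations of infinite relative entropy. For rough flows of small amplitude we also prove that compactness of the specific entropy and the transverse velocity implies compactness of the whole solution. The macroscopic bounds are a hypothesis throughout.
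\end{abstract}

\tableofcontents

\section{Introduction}

A gas of hard spheres with planar symmetry is described by
\begin{equation}\label{B}
f_t+\xi_1f_x=\frac1\ve Q(f,f),\qquad t>0,\quad x\in\R,\quad \xi\in\R^3,
\end{equation}
where $\ve>0$ is the Knudsen number, $Q(g,h)=Q_+(g,h)-g\,\nu(h)$, and
$$
Q_+(g,h)=\int_{\R^3}\int_{\mathbb S^2}\big((\xi-\xi_*)\cdot\Omega\big)_+\,g(\xi')h(\xi_*')\,d\Omega d\xi_*,
\qquad \nu(h)=\pi\int_{\R^3}|\xi-\xi_*|h(\xi_*)\,d\xi_*.
$$
Here $\xi'=\xi-[(\xi-\xi_*)\cdot\Omega]\Omega$ and $\xi_*'=\xi+\xi_*-\xi'$. As $\ve\to0$, the solution is expected to approach the local Maxwellian of an entropy solution of the compressible Euler equations.

For smooth Euler flows this limit is classical, see Caflisch \cite{Caf}. Weak Boltzmann shock profiles were constructed by Caflisch and Nicolaenko \cite{CN}, and their fine structure was described by Liu and Yu \cite{LY04,LY13} and Pogan and Zumbrun \cite{PZ}. Yu \cite{Yu} obtained the limit for finitely many non-interacting weak shocks, and Huang, Wang, Wang and Yang \cite{HWWY} for generic Riemann solutions. Wang and Yu \cite{WY} brought the $a$-contraction method into kinetic theory and proved the time-asymptotic stability of generic Riemann solutions. Choe, Kang and Kim \cite{CKK} derived from it the Euler limit for data whose squared $L^2$ distance to the Riemann datum is a small multiple of $\ve$. Very recently, general small BV solutions were derived in \cite{GD} from kinetic data of small total variation near a global Maxwellian.

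All these results are perturbative at the kinetic level. They do not say what happens if the kinetic data approach the Euler data only in the mean, for instance if they are far from equilibrium on many small intervals. This is the question of whether the Boltzmann equation \emph{selects} the BV solution. It cannot be settled by passing to the limit first. The limit is a priori only measure-valued, whereas the inviscid stability theory of shocks \cite{LV,GKV,CKrV} requires strong traces. In view of the recent convex integration results for one-dimensional systems \cite{Kr,CI}, such traces cannot be taken for granted. For the barotropic Navier--Stokes equations the selection problem was solved by Chen, Kang and Vasseur \cite{CKaV}.

In this paper we solve it for the Boltzmann equation and the full Euler system, in the class of solutions with bounded macroscopic densities. This class, defined by \eqref{H} below, is the one used in the conditional regularity theory \cite{IMS,IS}. It is the kinetic counterpart of the bounded weak solutions in \cite{CKrV}.

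We now describe the proof and its sources. As in Chen, Krupa and Vasseur \cite{CKrV}, we compare the limit with a front tracking approximation whose shocks are shifted, by means of a weighted relative entropy. Rarefaction waves and contact discontinuities are treated with the relative entropy multiplied by the temperature, as in \cite{CFL,SV,FLV}. The main task is to prove, for each weak shock, an inequality without additive error in which the jump of the weight is proportional to the shock strength. Its last step is the nonlinear Poincar\'e inequality of Kang and Vasseur \cite{KV}; see also \cite{KMV} for small perturbations of general viscous systems. Three difficulties must be overcome first.

First, there is no estimate on derivatives of $f$. We show that outside a set whose size is controlled by the entropy dissipation, the \emph{difference} of $f$ and the shock profile obeys the Navier--Stokes--Fourier constitutive law, with a small relative error in $L^2$. Secondly, the kinetic entropy relative to the profile involves the logarithm of the profile, whose behavior at large velocities is not known precisely. We avoid it by gluing two entropies: the fluid entropy of the mollified moments where the constitutive law holds, and Boltzmann's entropy elsewhere. Thirdly, the viscosity matrix is degenerate, while the Poincar\'e inequality needs the exact diffusion coefficient of the shock. We recover this coefficient by adding space-time Jacobians, a nonlinear form of the compensating functions of \cite{SK}.

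Let $\varphi(\xi)=(1,\xi,\frac12|\xi|^2)$. The moments of $f$ are
$$
U=\int\varphi f\,d\xi=\big(\rho,\rho u,\rho(\theta+\tfrac12|u|^2)\big),
$$
and $\M[U]=\rho(\frac{4\pi}3\theta)^{-3/2}\exp(-\frac{3|\xi-u|^2}{4\theta})$ is the Maxwellian with these moments. We put
$$
v=1/\rho,\qquad p=\tfrac23\rho\theta,\qquad s=\log\theta+\tfrac23\log v .
$$
The Euler flux, the entropy pair and the entropy variable are
$$
\F(U)=\int\xi_1\varphi\,\M[U]d\xi,\qquad
(\eta,q)(U)=\int(1,\xi_1)\M[U]\log\M[U]d\xi,\qquad V=\eta'(U).
$$
The Lagrangian coordinate $y$ is defined by $dy=\rho\,dx-\rho u_1dt$ and $y(0,0)=0$. In this coordinate the Euler system reads
\begin{equation}\label{E}
v_t-u_{1y}=0,\qquad u_{1t}+p_y=0,\qquad u_{2t}=u_{3t}=0,\qquad
(\theta+\tfrac12u_1^2)_t+(pu_1)_y=0 .
\end{equation}

The paper is organized as follows. Section 2 recalls BV solutions and shock profiles and states the results. In Section 3 the stability theorems are reduced to an inequality for one shock. Section 4 concerns the collision operator, and Sections 5 and 6 contain the microscopic and the weighted relative entropy estimates. Section 7 proves the compactness theorem. A pointwise bound is proved in the Appendix.

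\emph{Notations.} We write $\la\xi\ra=(1+|\xi|^2)^{1/2}$, $\T=\partial_t+\xi_1\partial_x$, $\nabla=(\partial_t,\partial_x)$, and
$$
\|g\|=\|\la\xi\ra^{11}g\|_{L^2_\xi},\quad \|g\|_-=\|\la\xi\ra^{10}g\|_{L^2_\xi},\quad
H(f|\M)=f\log\frac f\M-f+\M,\quad D(f)=-\int Q(f,f)\log f\,d\xi .
$$
The relative quantities are
\begin{gather*}
\eta(U|\bar U)=\eta(U)-\eta(\bar U)-\bar V\cdot(U-\bar U),\qquad
q(U|\bar U)=q(U)-q(\bar U)-\bar V\cdot(\F(U)-\F(\bar U)),\\
\F(U|\bar U)=\F(U)-\F(\bar U)-\F'(\bar U)(U-\bar U).
\end{gather*}
Convolutions act on $x$ only. We fix $\chi=\chi_0*\chi_0$, where $\chi_0\ge0$ is smooth, even, supported in $[-\frac12,\frac12]$ and has integral one. Unless indicated otherwise, constants $c,C$ depend only on the number $K$ in \eqref{H}.

\section{Preliminaries and main result}

\subsection{Entropy solutions with small variation}

Let $\K_0=\{K^{-1}\le v,\theta\le K,\ |u|\le K\}$. For data with values near $\K_0$ and small total variation, \eqref{E} generates an $L^1$-Lipschitz semigroup $S_t$, whose trajectories are the limits of the Glimm and front tracking schemes \cite{Br}. The components $u_2,u_3$ do not change in time. We use the following error estimate, see \cite[Theorem 2.9]{Br} and \cite[Section 13]{BB}. Let $W(t)$ be Lipschitz in $L^1_{\rm loc}$ with small variation, and let $I_t$ be an interval whose end points move inwards faster than all characteristics. Then
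\begin{equation}\label{err}
\|W(t)-S_tW(0)\|_{L^1(I_t)}\le C\int_0^t\liminf_{h\downarrow0}\frac1h\|W(\tau+h)-S_hW(\tau)\|_{L^1(I_{\tau+h})}\,d\tau .
\end{equation}

\subsection{Boltzmann shock profile}

At a state $U$, let $\LL g=Q(\M[U],g)+Q(g,\M[U])$, and let $\PP_1g=g-\M'[U]\int\varphi g\,d\xi$ be the microscopic projection. For $Z\in\R^5$ put
$$
\Xi(U)Z=\PP_1(\xi_1\M'[U]Z),\qquad B(U)Z=-\int\xi_1\varphi\,\LL^{-1}\Xi(U)Z\,d\xi .
$$
Thus $B$ is the Navier--Stokes--Fourier viscosity matrix. The matrix $\eta''B$ is symmetric, and on compact sets of states
\begin{equation}\label{visc}
Z\cdot\eta''BZ\sim\|\Xi Z\|_{L^1_\xi}^2\sim|du(Z)|^2+|d\theta(Z)|^2 .
\end{equation}

Let $(U_l,U_r)$ be a weak $1$-shock, seen in the Eulerian frame where it is at rest, so that $\F(U_l)=\F(U_r)$. Let $r_1,\dots,r_5$ be eigenvectors of $\F'(U_l)$, orthonormal for $\eta''(U_l)$, with eigenvalues $\lambda_1<\lambda_2\le\dots\le\lambda_5$. Put $l_i=\eta''(U_l)r_i$ and
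$$
\delta=l_1\cdot(U_r-U_l),\qquad\beta=-l_1\cdot\F''(U_l)(r_1,r_1),\qquad\mu=l_1\cdot B(U_l)r_1 .
$$
We orient $r_1$ so that $\delta>0$. Then $\beta,\mu,\lambda_2\ge c$ and $\lambda_1=O(\delta)$.

\begin{lemma}\label{prof}
{\rm(see \cite{LY13,PZ} and \cite[Lemma 2.3]{WY})} For small $\delta$ there is a solution $F^S(x,\xi)$ of $\xi_1F^S_x=Q(F^S,F^S)$ which connects $\M[U_l]$ to $\M[U_r]$. Its moments $U^S$ satisfy $\omega_0:=l_1\cdot U^S_x>0$ and
\begin{gather*}
U^S_x=\omega_0(r_1+O(\delta)),\qquad|U^S_{xx}|\le C\delta\omega_0,\qquad
\|F^S_x\|+\|F^S-\M[U^S]\|\le C\omega_0,\\
\F(U^S)-\F(U_l)=B(U^S)U^S_x+O(\delta\omega_0).
\end{gather*}
\end{lemma}

In \cite{WY} this is stated for a $3$-shock, in the Lagrangian coordinate and with a stronger Gaussian norm. The form above follows by reflection and $dy=\rho\,dx$. We shall use the mollified profile:
$$
\bar U=\chi*U^S,\qquad z=l_1\cdot(\bar U-U_l)/\delta\in(0,1),\qquad\omega=\delta z' .
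$$
Since $|\omega_0'|\le C\delta\omega_0$ and $\bar U-U^S=O(\delta\omega_0)$, the estimates of Lemma \ref{prof} also hold for $(\bar U,\omega)$. In particular $\bar U=U_l+z(U_r-U_l)+O(\delta^2z(1-z))$. Using $\F(U_l)=\F(U_r)$ and $\lambda_1=O(\delta)$, we find
$$
l_1\cdot(\F(\bar U)-\F(U_l))=\tfrac12\beta\delta^2z(1-z)(1+O(\delta)).
$$
The last relation of Lemma \ref{prof} then gives
\begin{equation}\label{z}
z'=\frac{\beta\delta}{2\mu}\,z(1-z)\,(1+O(\delta)).
\end{equation}

\subsection{Main result}

By a solution of \eqref{B} on $[0,T]$ we mean a nonnegative mild solution for which $\la\xi\ra^{20}f$ is bounded. This bound may depend on $\ve$. Our hypothesis is that, with $K$ independent of $\ve$,
\begin{equation}\label{H}
\rho^\ve\ge\frac1K,\qquad\int(1+|\xi|^2+\log_+f^\ve)f^\ve d\xi\le K\quad\text{on }[0,T]\times\R,
\qquad f^\ve_0\le K\la\xi\ra^{-20}.
\end{equation}
In the first two theorems each solution is written in its own Lagrangian coordinate.

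\begin{theorem}\label{main}
For every $K>1$ there are $\delta_0,C>0$ with the following property. Let $U_0:\R\to\K_0$ have total variation at most $\delta_0$, and let $f^\ve$ be solutions of \eqref{B} on $[0,T]$ satisfying \eqref{H}. Then, for every $R>0$,
\begin{multline}\label{stab}
\limsup_{\ve\to0}\ \sup_{0\le t\le T}\int_{|y|\le R}\int|f^\ve(t)-\M[S_tU_0]|\,d\xi dy\\
\le C\sqrt{R+T}\,\Big(\limsup_{\ve\to0}\int_{|y|\le R+CT}\int H(f_0^\ve|\M[U_0])\,d\xi dy\Big)^{1/2}.
\end{multline}
In particular, if $f^\ve_0\to\M[U_0]$ in $L^1_{\rm loc}$, then $f^\ve(t)\to\M[S_tU_0]$ in $L^1_{\rm loc}$, uniformly on $[0,T]$.
\end{theorem}

\begin{theorem}\label{riem}
Let $U^{\rm R}(y/t)$ be a Riemann solution of \eqref{E} with values in $\K_0$ and end states $U_\pm$. Suppose that its shocks have strength at most $\delta_0$; its rarefaction waves and its contact discontinuity may have any strength. Then \eqref{stab} holds with $U^{\rm R}$ in place of $S_tU_0$. Consequently, if $f$ solves \eqref{B} with $\ve=1$, satisfies \eqref{H} for all time, and
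$$
\lim_{R\to\infty}\frac1R\sum_\pm\int_{0<\pm y<R}\int|f_0-\M[U_\pm]|\,d\xi dy=0,
$$
then, for every $R>0$,
$$
\lim_{t\to\infty}\frac1t\int_{|y|\le Rt}\int|f(t)-\M[U^{\rm R}(y/t)]|\,d\xi dy=0 .
$$
\end{theorem}

The third result is stated in Eulerian coordinates and involves no reference solution.

\begin{theorem}\label{comp}
For every state $U_*$ there is $\delta_1>0$ with the following property. Let $f^\ve$ be solutions satisfying \eqref{H} and $|U^\ve-U_*|\le\delta_1$. Suppose that $s^\ve,u_2^\ve,u_3^\ve$ converge in $L^1_{\rm loc}((0,T)\times\R)$. Then a subsequence of $f^\ve$ converges in $L^1_{\rm loc}$ to $\M[U]$, where $U$ is an entropy solution of the Euler equations.
\end{theorem}

\begin{remark}
The right-hand side of \eqref{stab} need not be small. In units of the mean free path, convergence holds for initial relative entropies of size $o(1/\ve)$, whereas \cite{WY,CKK} need a small constant. In contrast with \cite{GD}, the kinetic data may have infinite variation.
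\end{remark}

\begin{remark}
The theorems are conditional: we do not prove \eqref{H}. It holds for solutions that stay uniformly close to a Maxwellian and whose data have the stated decay, but for general large data no such bound is known. The threshold $\delta_0$ depends on $K$, and strong shocks are not covered.
\end{remark}

\begin{remark}
Theorem \ref{comp} is a compensated compactness result for the non-isentropic Euler system, for which the large families of entropies of $2\times2$ systems are not available; compare DiPerna \cite{DiP}. Some assumption on $s^\ve$ is necessary, since entropy waves persist and interact resonantly with sound \cite{MR}.
\end{remark}

\section{Proof of main result}

\subsection{Passage to the limit}

The following lemma is proved in the Appendix.

\begin{lemma}\label{point}
Under \eqref{H} one has $f^\ve\le C\la\xi\ra^{-20}$ on $[0,T]\times\R\times\R^3$.
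\end{lemma}

Hence the moments $U^\ve$ stay in a compact set of states. We fix a compact convex set $\K$ of states which contains this set and a neighborhood of $\K_0$. The local conservation laws hold, and so does
\begin{equation}\label{Hth}
\partial_t\int f\log f\,d\xi+\partial_x\int\xi_1f\log f\,d\xi\le-\frac1\ve D(f).
\end{equation}
For \eqref{Hth}, multiply \eqref{B} by $\log(f+\alpha e^{-|\xi|^2})$ and use Fatou's lemma as $\alpha\to0$. Thus $\iint D(f^\ve)=O(\ve)$ on bounded sets. By Lemma \ref{lam} below,
\begin{equation}\label{leq}
\|f^\ve-\M[U^\ve]\|+|U^\ve-\chi_\ve*U^\ve|\to0\quad\text{in }L^1_{\rm loc},\qquad\chi_\ve=\ve^{-1}\chi(\cdot/\ve).
\end{equation}

For a constant state $\hat U$ put
$$
e^\ve_{\hat U}=\tfrac23\hat\theta\,v^\ve\!\int H(f^\ve|\M[\hat U])d\xi,\qquad
j^\ve_{\hat U}=\tfrac23\hat\theta\int(\xi_1-u_1^\ve)H(f^\ve|\M[\hat U])d\xi .
$$
The Lagrangian change of variables is uniformly bi-Lipschitz, so $\partial_te^\ve_{\hat U}+\partial_yj^\ve_{\hat U}\le0$. When $f=\M[U]$, these two quantities equal
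\begin{equation}\label{ej}
\begin{aligned}
e(U|\hat U)&=\tfrac23\hat\theta\,v\,\eta(U|\hat U)
=\theta-\hat\theta+\tfrac12|u-\hat u|^2+\hat p(v-\hat v)-\hat\theta(s-\hat s),\\
j(U|\hat U)&=\tfrac23\hat\theta\,\big(q(U|\hat U)-u_1\eta(U|\hat U)\big)=(p-\hat p)(u_1-\hat u_1).
\end{aligned}
\end{equation}
Choose a sequence $\ve\to0$ realizing the left-hand side of \eqref{stab}. By Helly's theorem, along a subsequence and for all $\hat U\in\K$, we have $j^\ve_{\hat U}\rightharpoonup j_{\hat U}$ and $e^\ve_{\hat U}(t)\rightharpoonup e_{\hat U}(t)$ weakly-$*$ for every $t$. The limits satisfy
\begin{equation}\label{ent}
\partial_te_{\hat U}+\partial_yj_{\hat U}\le0 .
\end{equation}
By \eqref{leq}, any affine inequality between the functions \eqref{ej} that holds for all $U\in\K$ also holds almost everywhere for the limits.

\subsection{Construction of shifts}

A \emph{front} consists of a Lipschitz curve $y=\gamma(t)$, $t_0\le t\le T$, two states $U_l,U_r$ and two weights $a_l,a_r\ge0$. Let $(\mathsf e,\mathsf j)$ equal $a_l(e_{U_l},j_{U_l})$ for $y<\gamma(t)$ and $a_r(e_{U_r},j_{U_r})$ for $y>\gamma(t)$. We say that the front has \emph{production at most} $P(t)$ if
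\begin{equation}\label{prod}
-\iint\big(\mathsf e\,\partial_t(\Phi^2)+\mathsf j\,\partial_y(\Phi^2)\big)dydt\le\int\Phi_0^2P\,dt
\end{equation}
for all $\Phi=\Phi_0(t)\Phi_1(t,y)$ of the following type. Both factors are smooth with values in $[0,1]$, $\Phi_0$ has compact support in $(t_0,T)$, and $\Phi_1$ vanishes for large $|y|$ and equals $1$ near the curve.

\begin{lemma}\label{straight}
Let $\dot\gamma=\sigma$ be constant. If $a_l=a_r=1$, the production is at most
\begin{itemize}
\item[(i)] $C(1+|\sigma|)|U_l-U_r|$ in general;
\item[(ii)] $0$ for a contact discontinuity with $\sigma=0$;
\item[(iii)] $C|U_l-U_r|^2$ if $U_l,U_r$ are joined by a rarefaction wave and $\sigma$ is one of its speeds.
\end{itemize}
Moreover, there is $\Lambda$ such that the production is at most $0$ if $a_l=0$ and $\sigma\ge\Lambda$, or if $a_r=0$ and $\sigma\le-\Lambda$.
\end{lemma}

\pf Replace the indicator of $\{y>\gamma(t)\}$ by smooth increasing functions of $y-\gamma(t)$, and use \eqref{ent}. This shows that the production is at most
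$$
\sup_{U\in\K}\ \big\{a_r(j-\sigma e)(U|U_r)-a_l(j-\sigma e)(U|U_l)\big\}.
$$
This gives (i), (ii) and the last assertion, because $|j|\le Ce$. For (iii), let $\hat U$ move from $U_l$ to $U_r$ along the rarefaction curve, with characteristic speed $\hat\sigma$. Then $d\hat p=\hat\sigma d\hat u_1$, $\hat\sigma d\hat v=-d\hat u_1$, $d\hat\theta=-\hat p\,d\hat v$ and $d\hat u_1>0$. Hence
$$
dj-\hat\sigma\,de=-\big[p-\hat p+\hat\sigma^2(v-\hat v)-\hat p(s-\hat s)\big]\,d\hat u_1\le0,
$$
since $p=\frac23e^sv^{-5/3}$ is convex in $(v,s)$. It remains to use $|\sigma-\hat\sigma|\le C|U_l-U_r|$. \qed

The strength of a wave is measured by the usual parameter on its wave curve. The next proposition is the key estimate. It is proved in Sections 5 and 6.

\begin{proposition}\label{key}
There are $k,\Lambda,c,\delta_2>0$ such that the following holds. Let $(U_l,U_r)$ be a $1$-shock near $\K_0$, with strength $\varsigma\le\delta_2$ and Lagrangian speed $\sigma$. Then from every point $(t_0,y_0)$ there starts a Lipschitz curve $\gamma$, with $-\Lambda\le\dot\gamma\le-c$, such that the front with weights $a_l=e^{k\varsigma}$, $a_r=1$ has production at most $-c\varsigma|\dot\gamma-\sigma|^2$. For a $3$-shock the same holds with $c\le\dot\gamma\le\Lambda$, $a_l=1$ and $a_r=e^{k\varsigma}$.
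\end{proposition}

We enlarge $\Lambda$ so that it serves in both statements and exceeds all characteristic speeds.

\subsection{Construction of ansatz and weight function}

Fix $\iota>0$ and a piecewise constant function $W(0)$ with $\|W(0)-U_0\|_{L^\infty}\le\iota$ and variation at most $\delta_0$. We run the front tracking algorithm of \cite[Chapter 7]{Br} for $(v,u_1,\theta)$, with its accurate and simplified Riemann solvers and with non-physical fronts of speed $2\Lambda$. The jumps of $(u_2,u_3)$ are fixed contact fronts, which the other fronts cross without change. We make two modifications.

First, each shock travels along the curve given by Proposition \ref{key}. Secondly, when adjacent fronts meet, we resolve the interaction of one meeting pair. We then displace the fronts slightly, preserving their order, so that all positions are distinct, and restart the shock curves. The fronts created at $t=0$ are separated in the same way. The sum of all displacements is chosen less than $\iota$.

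The speeds of different families remain separated, and adjacent rarefaction fronts of one family do not meet. Thus only approaching fronts interact, and two given fronts interact at most once. These are the only properties of the speeds used in the standard estimates of the scheme, as observed in \cite{CKrV}. For small $\delta_0$, and a small enough threshold for the simplified solver, we therefore have the following facts.
\begin{itemize}
\item There are finitely many fronts and interactions, and $W(t)$ has variation at most $C\delta_0$.
\item Each rarefaction front has strength at most $C\iota$, and the non-physical fronts have total strength at most $\iota$.
\item When fronts of strengths $\varsigma',\varsigma''$ interact, the Glimm interaction potential $\mathcal Q\le C\delta_0^2$ decreases by at least $\varsigma'\varsigma''/2$. The total strength of the shocks in each family increases by at most $C_1\varsigma'\varsigma''$.
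\end{itemize}
Following \cite{CKrV}, define the weight by
$$
\frac1k\log a(t,y)=\sum_{1\text{-shocks to the right of }y}\varsigma\ +\sum_{3\text{-shocks to the left of }y}\varsigma\ +\ 4C_1\mathcal Q(t).
$$
Then $1\le a\le C$. The weight jumps only across shocks, with the ratios required in Proposition \ref{key}. At an interaction it does not increase, except on the intervals swept by the displacements.

\subsection{Proof of Theorem \ref{main}}

Let $I_t=\{|y|\le R+3\Lambda(T-t)\}$, and put
$$
E(t)=\int_{I_t}a(t,y)\,e_{W(t,y)}(t,y)\,dy .
$$
Define $E^\ve$ in the same way with $e^\ve$. Then $E^\ve(t)\to E(t)$ for every $t$. Since the fluxes are bounded, there is $C_W$ such that $E^\ve(t)-C_Wt$ and $E(t)-C_Wt$ are nonincreasing between interaction times. Their upward jumps at the interaction times add up to at most $C\iota$.

Regard the end points of $I_t$ as fronts with outer weight zero. On a compact time interval where all fronts are disjoint, choose for each front a function $\Phi_1$ as in \eqref{prod}, with disjoint supports. Add the inequalities \eqref{prod}, and test \eqref{ent} between the fronts with the remainder $\Phi_0^2(1-\sum\Phi_1^2)$. Lemma \ref{straight} and Proposition \ref{key} give
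$$
\frac{dE}{dt}+c\sum_{\text{shocks in }I_t}\varsigma|\dot\gamma-\sigma|^2\le C\iota
$$
in the sense of distributions. Let $H_0$ be the upper limit on the right of \eqref{stab}. We obtain
\begin{equation}\label{apr}
\limsup_{\ve\to0}\sup_{t\le T}E^\ve(t)+\int_0^T\sum_{\text{shocks in }I_t}\varsigma|\dot\gamma-\sigma|^2dt\le CH_0+C(1+R+T)\iota .
\end{equation}
Here the uniformity in $t$ follows from the convergence on a fine grid of times and the one-sided Lipschitz bound.

Next apply \eqref{err} between the interaction times, and add the displacements. By the Cauchy--Schwarz inequality,
$$
\|W(t)-S_tU_0\|_{L^1(I_t)}\le C\Big(\delta_0T\int_0^T\sum\varsigma|\dot\gamma-\sigma|^2dt\Big)^{1/2}+C(1+R+T)\iota .
$$
The Csisz\'ar--Kullback inequality gives
$$
\int_{I_t}\int|f^\ve-\M[W]|\,d\xi dy\le C\big(|I_t|E^\ve(t)\big)^{1/2}.
$$
Combining these estimates with \eqref{apr} and letting $\iota\to0$ proves \eqref{stab}. The last assertion of the theorem follows by dominated convergence. \qed

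\subsection{Time-asymptotic behaviors}

To prove Theorem \ref{riem}, split the rarefaction waves into fronts of strength at most $\iota$, keep the contact discontinuity at $y=0$, and shift each shock by Proposition \ref{key}. The $1$-fronts move to the left and the $3$-fronts to the right, so no interaction occurs. Lemma \ref{straight} needs no smallness. Hence \eqref{apr} holds, while
$$
\|W(t)-U^{\rm R}(\cdot/t)\|_{L^1}\le C\sum\varsigma|\gamma(t)-\sigma t|+Ct\iota .
$$
Since the shocks stay in $|y|\le\Lambda T$, we use \eqref{apr} with $R+\Lambda T$ in place of $R$, and obtain \eqref{stab}. The large-time statement is \eqref{stab} at $t=T=1$ for $f^\ve(t,y,\xi)=f(t/\ve,y/\ve,\xi)$. \qed

\section{Properties for the collision operator}

In Sections 4--6 we use Eulerian coordinates divided by $\ve$. Thus
\begin{equation}\label{class}
\T f=Q(f,f),\qquad0\le f\le C\la\xi\ra^{-20},\qquad\rho\ge1/K .
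\end{equation}
We recall the standard estimates
\begin{equation}\label{bil}
\|Q(g,h)\|_-\le C\|g\|\|h\|,\qquad\|Q(f,f)\|_{L^1_\xi}^2\le CD(f),
\end{equation}
the second one for $f$ bounded as in \eqref{class}. For hard spheres $Q_+$ is symmetric, and Carleman's formula \cite{Car} reads
\begin{equation}\label{carl}
Q_+(g,h)(\xi)=\int_{\R^3}\frac{g(\xi')}{|\xi-\xi'|}\int_{\xi+(\xi-\xi')^\perp}h(\xi_*')\,d\xi_*'\,d\xi' .
\end{equation}

We use two results of Gualdani, Mischler and Mouhot \cite[Section 4]{GMM} for the standard Maxwellian and the weight $\la\xi\ra^{10}$.
\begin{itemize}
\item[(a)] One can write $\LL=-\nu+\mathbf K_1+\mathbf K_2$, where $\nu\sim\la\xi\ra$, $\|\mathbf K_1g\|_-\le\frac12\|\nu g\|_-$, and $\mathbf K_2$ is compact from $\|\cdot\|$ to $\|\cdot\|_-$.
\item[(b)] On a torus, in $L^2_{x,\xi}(\la\xi\ra^{10})$, the semigroup generated by $\LL-\xi\cdot\nabla_x$ converges exponentially to the projection onto the $x$-independent elements of $\ker\LL={\rm span}(\varphi\M)$.
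\end{itemize}

\begin{lemma}\label{lin}
Let $\LL,\PP_1$ be taken at a constant state in $\K$. Let $\varpi$ be a compactly supported finite measure on $\R$ with total mass zero. For every $\alpha>0$ there is $C_\alpha$ such that
$$
\iint\big(\|\PP_1g\|^2+\|\varpi*g\|^2\big)dxdt\le\alpha^2\iint\|g\|^2dxdt+C_\alpha\iint\|(\T-\LL)g\|_-^2dxdt .
$$
\end{lemma}

\pf By scaling and Galilean invariance we may take the standard Maxwellian. For $n\in\R^2$ put $\tau_n=i(n_0+n_1\xi_1)$. We claim that
\begin{equation}\label{res}
\|g\|\le C_r\|(\tau_n-\LL)g\|_-\quad\text{for }|n|\ge r>0,\qquad\|\PP_1g\|\le C\|\LL g\|_- .
\end{equation}
Since $|\nu+\tau_n|\ge\nu$, (a) gives
\begin{equation}\label{res2}
\|g\|\le C\|(\tau_n-\LL)g\|_-+C\Big\|\frac\nu{\nu+\tau_n}\mathbf K_2g\Big\|_- .
\end{equation}
Suppose that $\|g_j\|=1$, $(\tau_{n_j}-\LL)g_j\to0$ and $g_j\rightharpoonup g$. If $|n_j|\to\infty$, the multiplier in \eqref{res2} tends to zero locally in measure. This contradicts the compactness of $\mathbf K_2$. If $n_j\to n$, then $g\ne0$ by \eqref{res2}, and $(\tau_n-\LL)g=0$. By (b), $n=0$ and $g\in\ker\LL$. This proves the first bound in \eqref{res}, and the second follows by taking $n_j=0$ and $g_j=\PP_1g_j$.

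Now use Plancherel's theorem in $(t,x)$. For $|n|\ge r$ apply the first bound. For $|n|<r$ the symbol of $\varpi$ is $O(r)$, and $\|\PP_1\hat g\|\le Cr\|\hat g\|+C\|(\tau_n-\LL)\hat g\|_-$. \qed

We call a square $\mathcal B$ of the $(t,x)$ plane \emph{$\vartheta$-regular} if $\|f-\M[\hat U]\|\le\vartheta$ almost everywhere on the concentric square $3\mathcal B$, for some constant $\hat U\in\K$.

\begin{lemma}\label{lam}
For all $R,\vartheta>0$ there are $R',c'>0$ with the following property. If a square of side $R$ is not $\vartheta$-regular, and \eqref{class} holds on the concentric square of side $R'$, then $\iint D(f)\ge c'$ on the latter.
\end{lemma}

\pf First let $f_n(\xi)$ satisfy the bounds in \eqref{class}, with $D(f_n)\to0$. The sequence $Q_+(f_n,f_n)$ is compact in $L^1$ by Lions \cite{Li}. The sequence $\nu(f_n)\ge c$ is locally uniformly compact, and $Q(f_n,f_n)\to0$. So $f_n$ is compact in $L^1$, and its limits are Maxwellians.

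If the lemma fails, there are solutions $f_n$ on squares of side $n$, with $\iint D(f_n)\to0$, whose central square of side $R$ is not $\vartheta$-regular. By velocity averaging \cite{GLPS} and the previous paragraph, a subsequence converges in $L^1_{\rm loc}$ to a local Maxwellian $e^{b(t,x)\cdot\varphi}$. Here $b=(b_0,\dots,b_4)$ is bounded and $\T(b\cdot\varphi)=0$ on $\R^2$. Comparing powers of $\xi$ shows that $b_2,b_3,b_4$ are constant and
$$
\partial_xb_1=\partial_tb_0=\partial_tb_1+\partial_xb_0=0 .
$$
Since $b$ is bounded, it is constant. Call the limit $\hat\M$.

The difference $g_n=f_n-\hat\M$ solves
$$
\T g_n+\nu(\hat\M)g_n=Q_+(g_n,f_n+\hat\M)-f_n\nu(g_n).
$$
By \eqref{carl}, the right-hand side is bounded by $\pi_n(t,x)=C\|g_n(t,x)\|_{L^1_\xi}^{2/3}$, which is bounded and tends to zero in $L^1_{\rm loc}$. Thus, for fixed $S$,
$$
|g_n(t,x,\xi)|\le Ce^{-cS}+\frac CS+\int_{1/S}^S\pi_n(t-\tau,x-\tau\xi_1)\,d\tau .
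$$
The integral of the last term over a bounded set of $\xi$ is controlled by a space-time integral of $\pi_n$. With the bound in \eqref{class}, it follows that $\|g_n\|\to0$ locally uniformly in $(t,x)$. This is a contradiction. \qed

In the original variables, a bounded region contains $O(\ve^{-2})$ squares of side $R\ve$, and only $O(\ve^{-1})$ of them are not $\vartheta$-regular. This proves \eqref{leq}.

\section{Microscopic estimates}

We work in the rest frame of a weak $1$-shock. The change of frame only alters $\K$ and the constant in \eqref{class}. Let $X(t)$ be Lipschitz with $\delta|\dot X|\le1$. From now on $\bar U,z,\omega$ and $\bar f:=F^S$ are evaluated at $x-X(t)$, and $U$ denotes the \emph{mollified} moments. Put
\begin{gather*}
U=\chi*\int\varphi f\,d\xi,\qquad Z=U-\bar U,\qquad\M=\M[U],\qquad\bar\M=\M[\bar U],\qquad g=f-\bar f,\\
\G=g-(\M-\bar\M),\qquad\G_1=\chi*g-(\M-\bar\M),\\
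\Pi=\chi*\int\xi_1\varphi f\,d\xi-\F(U),\qquad\bar\Pi=\F(U_l)-\F(\bar U).
\end{gather*}
Then $\int\varphi\G_1d\xi=0$, $\Pi-\bar\Pi=\int\xi_1\varphi\G_1d\xi$, and
\begin{equation}\label{mac}
U_t+\F(U)_x=-\Pi_x,\qquad\bar U_t+\F(\bar U)_x=-\bar\Pi_x-\dot X\bar U_x,\qquad
|\bar\Pi|\le C\omega,\quad|\bar\Pi_x|\le C\delta\omega .
\end{equation}
We measure the perturbation and the lower order terms by
$$
\g=\|\G\|+|Z_x|,\qquad\e=\omega(|Z|+|\dot X|).
$$
Since $\|(\M-\bar\M)_x\|\le C(|Z_x|+\omega|Z|)$, we have
\begin{equation}\label{loc}
|Z_t|^2+\|\G_1\|^2+|\Pi-\bar\Pi|^2\le C\int_{x-1}^{x+1}(\g^2+\e^2)\,dx' .
\end{equation}
The defect in the Navier--Stokes--Fourier closure is the bounded function
\begin{multline*}
\rr=\|\G-\LL^{-1}\Xi Z_x\|+|\Pi-\bar\Pi+BZ_x|+|Z_t+\F'Z_x|\\
+\big\|\chi*\big(Q(f,f)-Q(\bar f,\bar f)\big)-\Xi Z_x\big\|_-,
\end{multline*}
where $\LL,\Xi,B,\F'$ are taken at $U(t,x)$. In the next lemma $Z$ need not be small.

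\begin{lemma}\label{clos}
For every $\alpha>0$ there are $R,\vartheta,C_\alpha>0$ such that, if $\delta\le\vartheta$ and $\mathcal B$ is a $\vartheta$-regular square of side $R$, then
$$
\iint_{\mathcal B}\rr^2\le\alpha^2\iint_{3\mathcal B}\g^2+C_\alpha\iint_{3\mathcal B}\e^2 .
$$
\end{lemma}

\pf We take $\LL,\PP_1,\M',\Xi,B,\F'$ at the constant state $\hat U$ of the square. Since $|U-\hat U|\le C\vartheta$, this changes $\rr$ by $o_{\vartheta\to0}(1)|Z_x|$. Call a term \emph{negligible} if its $L^2$ norm is at most
$$
\alpha'\|\g\|_{L^2(3\mathcal B)}+C_{\alpha'}\|\e\|_{L^2(3\mathcal B)},
$$
where $\alpha'$ can be made arbitrarily small by taking $R$ large and $\vartheta$ small. Source terms are measured in $\|\cdot\|_-$ and other terms in $\|\cdot\|$. The norm is taken on a square that shrinks from $2\mathcal B$ to $\mathcal B$ in finitely many equal steps during the proof.

\step{1}{Differences of $g$.} Let $Q^s$ be the symmetrization of $Q$. Then
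$$
Q(f,f)-Q(\bar f,\bar f)=Q^s(f+\M,\G)+Q^s\big(\G+2(\M-\bar\M),\bar f-\bar\M\big)=\LL\G+N,
$$
where $\|N\|_-\le C(\vartheta\g+\e)$ by \eqref{bil}. Hence
$$
(\T-\LL)g=N-\LL(\M-\bar\M)+\dot X\bar f_x .
$$
Moreover $(\M-\bar\M)_x=\M'Z_x+O(\vartheta\g+\e)$ and $\LL\M'=0$. Let $\varpi$ be one of the measures $\chi_0'$, $\chi'$ and $\boldsymbol\delta-\chi$, where $\boldsymbol\delta$ is the Dirac mass. Then $(\T-\LL)(\varpi*g)$ is negligible, and $\varpi*g$ is bounded in $L^2$ by $C\|\g+\e\|_{L^2(3\mathcal B)}$.

Multiply $\varpi*g$ by a cutoff with gradient $O(1/R)$ and apply Lemma \ref{lin}. We find that $\PP_1(\varpi*g)$ and $\varpi*\varpi*g$ are negligible. In particular $\chi''*g$ and $\chi'*g-\M'Z_x=\PP_1(\chi'*g)$ are negligible. So is
$$
\G-\G_1=(\boldsymbol\delta-\chi)*(\boldsymbol\delta-\chi)*g+(\boldsymbol\delta-\chi)*\chi*g ,
$$
because the last term is controlled by $\chi''*g$ through Taylor's formula.

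\step{2}{The constitutive law.} We have
$$
Z_x=\int\varphi\,\chi'*g\,d\xi,\qquad Z_t=-\int\xi_1\varphi\,\chi'*g\,d\xi+\dot X\bar U_x .
$$
By Step 1, $Z_t+\F'Z_x$, $Z_{xx}$ and $Z_{xt}$ are negligible. Up to negligible terms we therefore have
$$
\T(\M-\bar\M)=\xi_1\M'Z_x-\M'\F'Z_x=\Xi Z_x,\qquad
\chi*\big(Q(f,f)-Q(\bar f,\bar f)\big)=\LL\G_1 .
$$
For the second relation we used $\chi*\G-\G_1=(\boldsymbol\delta-\chi)*(\M-\bar\M)$. The mollified equation for $g$ now shows that $(\T-\LL)\G_1+\Xi Z_x$ is negligible.

Consequently $\G_2=\G_1-\LL^{-1}\Xi Z_x$ is microscopic, and $(\T-\LL)\G_2$ is negligible. A last application of Lemma \ref{lin}, with a cutoff, shows that $\G_2=\PP_1\G_2$ is negligible. All four terms in $\rr$ are thus negligible. \qed

Let $\psi=\psi^\ve$ be Lipschitz, with $0\le\psi\le1$ and $|\nabla\psi|=O(\ve)$. We assume that its support has diameter $O(1/\ve)$ and lies at a distance of order $1/\ve$ from the ends of the time interval. Write
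$$
[h]=\iint\psi^2h\,dxdt .
$$
Below, $O(1)$ denotes a quantity which is bounded as $\ve\to0$, but may depend on all other parameters. For points $P,P'$ at bounded distance, $\psi^2(P)\le2\psi^2(P')+O(\ve^2)$. So estimates on squares can be summed with the weight $\psi^2$, at the cost of a constant factor and an error $O(1)$. Also $\|\nabla\psi\|_{L^2}=O(1)$. For bounded Lipschitz functions $h_1,h_2$, an integration by parts then gives
\begin{equation}\label{jac}
\big|[J(h_1,h_2)]\big|\le O(1)\,[|\nabla h_2|^2]^{1/2},\qquad J(h_1,h_2):=h_{1x}h_{2t}-h_{1t}h_{2x}.
\end{equation}

For $\alpha>0$, the \emph{$\alpha$-grid} is a tiling by squares of the side $R$ given by Lemma \ref{clos}. A square of this grid is \emph{bad} if it is not $\vartheta$-regular. Its \emph{halo} is the concentric square of side $R'+2$, with $R'\ge R$ from Lemma \ref{lam}. Thus $\iint\chi*D(f)\ge c'$ on each halo. Summing Lemma \ref{clos} gives
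\begin{equation}\label{sumr}
[\rr^2\mathbf 1_{\text{good squares}}]\le C\alpha^2[\g^2]+C_\alpha[\e^2]+O(1).
\end{equation}
For a function $0\le\zeta\le1$, define the dissipation by
\begin{equation}\label{D}
\D=\big[\zeta\bb+(1-\zeta)\,\chi*D(f)\big],\qquad\bb=Z_x\cdot\eta''(U)B(U)Z_x\ge0 .
\end{equation}

\begin{lemma}\label{crude}
There are $\alpha_0,C_0>0$ such that, if $\zeta$ vanishes on the halos of the $\alpha_0$-grid and $\delta$ is small, then
$$
[\g^2]+[|\nabla Z|^2]\le C_0\big(\D+[\e^2]+[(1-\zeta)\omega^2]\big)+O(1).
$$
\end{lemma}

\pf Let $Z^\rho,Z^m$ be the mass and the first momentum component of $Z$. Since $Z_t=-\F'(U)Z_x+O(\rr)$,
$$
J(Z^\rho,Z^m)=\rho^2\,du_1(Z_x)^2-\tfrac23\theta(Z^\rho_x)^2-\tfrac23\rho Z^\rho_x\,d\theta(Z_x)+O(\rr|Z_x|).
$$
Together with \eqref{visc} and $\|\G\|\le C|Z_x|+\rr$, this gives
$$
c\,\g^2\le C(\bb+\rr^2)-J(Z^\rho,Z^m).
$$
By \eqref{visc}, \eqref{bil} and the last term of $\rr$, we also have $\bb\le C(\chi*D(f)+\omega^2+\rr^2)$. We use this for $(1-\zeta)\bb$ and integrate with the weight $\psi^2$.

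The Jacobian is absorbed by \eqref{jac} and \eqref{loc}. On good squares, $\rr^2$ is absorbed by \eqref{sumr} if $\alpha_0$ is small. On a bad square, the integral of the bounded function $\rr^2$ is at most $C$ times the integral of $(1-\zeta)\chi*D(f)$ over the halo. The halos have bounded overlap. Finally, $Z_t$ is estimated by \eqref{loc}. \qed

\section{Weighted relative entropy estimates}

We now prove Proposition \ref{key}. By reflection it suffices to treat a $1$-shock. In this section $|Z|^2=Z\cdot\eta''(U_l)Z$. We write
$$
w_i=l_i\cdot Z,\qquad w=w_1,\qquad Z^\perp=Z-wr_1,\qquad\la h\ra=\int h\,z'dx=\int_0^1h\,dz .
$$
For a large constant $A$, the weight is $a=1+A\delta(1-z)$. Define
\begin{align*}
\Y(Z)&=\Big\la\frac a\omega\bar V_x\cdot Z+A\,\eta(\bar U+Z|\bar U)\Big\ra,\\
\mathcal P(Z)&=\Big\la\frac\beta2w^2+\frac{A\beta}3w^3-cA|Z^\perp|^2+C\big(|Z||Z^\perp|+|Z|^3+A|Z|^4\big)\Big\ra ,
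\end{align*}
where $c,C$ are the constants in \eqref{tay} below. Since $\bar V_x=\omega(l_1+O(\delta))$, for $A\delta\le1$ we have
\begin{equation}\label{Ylow}
cA\la|Z|^2\ra-C\la|Z|^2\ra^{1/2}\le\Y(Z)\le CA .
\end{equation}

\subsection{A Poincar\'e inequality}

We use the following consequence of \cite[Proposition 3.3]{KV}. For every $N_0$ there is $\kappa\in(0,\frac1{10})$ such that, whenever $\int_0^1W^2dz\le N_0$,
\begin{equation}\label{KV}
(1+6\kappa)\la W^2\ra+\frac23\la W^3\ra\le\frac1{6\kappa}\la W^2+2W\ra^2+(1-6\kappa)\int_0^1z(1-z)W_z^2\,dz .
\end{equation}

\begin{lemma}\label{poin}
There is $\kappa\in(0,\frac1{10})$ with the following property. Given $c_0,b_0>0$, there are $\Gamma,A_*\ge1$ such that the inequality below holds for $A\ge A_*$ and for $\delta$ small, locally uniformly in $A$. Let $Z$ and $\tilde w$ be compactly supported Lipschitz functions of $x$. Suppose that $\bar U+Z\in\K$, $|\tilde w|\le|w|$, and $\tilde w=w$ outside $\Omega\cup\{|Z|\ge b_0\}$ for some set $\Omega$. Then
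$$
\mathcal P(Z)+\kappa\beta\la|Z|^2\ra\le\frac\Gamma2\Y(Z)^2+\frac1\delta\int\big((1-5\kappa)\mu\tilde w_x^2+c_0|Z_x|^2\big)dx+C_A\la\mathbf 1_\Omega\ra .
$$
\end{lemma}

\pf Put $\Delta=AZ$, $W=Aw$, $\tilde W=A\tilde w$, $Y=2A\Y$, and
$$
N=\la|\Delta|^2\ra,\qquad N_1=\int_0^1z(1-z)|\Delta_z|^2dz .
$$
Multiply the inequality by $2A^2/\beta$ and use \eqref{z}. It suffices to prove
\begin{multline}\label{goal}
\Big\la W^2+\frac23W^3-cA|\Delta^\perp|^2+C|\Delta||\Delta^\perp|+\frac CA(|\Delta|^3+|\Delta|^4)\Big\ra+2\kappa N\\
\le\frac\Gamma{4\beta}Y^2+(1-6\kappa)\int_0^1z(1-z)\tilde W_z^2dz+cc_0N_1+C_A\la\mathbf 1_\Omega\ra .
\end{multline}
With $z=(1+\cos\phi)/2$, the quantity $N_1$ is the Dirichlet integral of an axisymmetric function on the normalized unit sphere. Ladyzhenskaya's inequality gives
\begin{equation}\label{lady}
\la|\Delta|^4\ra\le CN(N+N_1),\qquad\la|\Delta|^3\ra\le CN(N+N_1)^{1/2}.
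\end{equation}
By \eqref{Ylow}, there is $N_0\ge1$ such that $Y\ge cN$ for $N\ge N_0$. We take $\kappa$ from \eqref{KV} for this $N_0$.

Suppose first that $N\ge N_0$. Since $|\Delta|\le CA$, the left-hand side of \eqref{goal} is at most
$$
C(N+\la|\Delta|^3\ra)\le cc_0N_1+C_{c_0}N^2 .
$$
So \eqref{goal} holds for $\Gamma$ large, independently of $A$. We also require $\Gamma\ge2\beta/\kappa$.

Suppose now that $N\le N_0$. For $i=1,2,3$,
$$
\la|W^i-\tilde W^i|\ra\le\frac2{Ab_0}\la|\Delta|^{i+1}\ra+C_A\la\mathbf 1_\Omega\ra .
$$
Also, by Taylor's formula,
$$
\big|Y-\la W^2+2W\ra\big|\le\la|\Delta^\perp|^2\ra+CA\delta N^{1/2}+C\delta N+\frac CA\la|\Delta|^3\ra .
$$
Let $o(1)$ refer to the limit $\delta\to0$ followed by $A\to\infty$. By \eqref{lady},
$$
\la\tilde W^2+2\tilde W\ra^2\le2Y^2+C\la|\Delta^\perp|^2\ra+o(1)(N+N_1)+C_A\la\mathbf 1_\Omega\ra .
$$
Similarly, the left-hand side of \eqref{goal} is at most
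$$
(1+6\kappa)\la\tilde W^2\ra+\frac23\la\tilde W^3\ra-4\kappa N-\frac{cA}2\la|\Delta^\perp|^2\ra+o(1)(N+N_1)+C_A\la\mathbf 1_\Omega\ra .
$$
Applying \eqref{KV} to $\tilde W$ proves \eqref{goal} for large $A$ and small $\delta$. \qed

\subsection{Proof of Proposition \ref{key}}

The constants $\kappa,\alpha_0,C_0$ are now fixed, and we put $c_0=\kappa/(2C_0)$, enlarging $C_0$ to allow for the change of norm. The remaining parameters are chosen in the order
$$
\alpha,\quad\alpha',\quad\ell,\quad b_1,\quad b_0,\quad\Gamma,\quad A,\quad\delta .
$$

\step{1}{Shift and cutoff.} Define the shift by
\begin{equation}\label{X}
\dot X=-\Gamma\,\Y\big(U(t)-\bar U\big),
\end{equation}
starting from the point with macroscopic Lagrangian coordinates $(t_0,y_0)$. The right-hand side is bounded by $C\Gamma A$ and is Lipschitz in $X$. So $X$ is defined up to the final time.

Let $\psi=\psi_0(t)\psi_1(t,x)$ be as in Section 5. We assume that both factors take values in $[0,1]$ and have gradient $O(\ve)$, and that $\psi_1=1$ for $|x-X(t)|\le c_\psi/\ve$. Put
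$$
\mathcal S=\delta\int\psi_0^2\big(\la|Z|^2\ra+\dot X^2\big)dt .
$$
Let $\Omega_b$ be the union of the halos of the $\alpha_0$-grid and of the $\alpha$-grid. For $\ell$ larger than their sides, put
$$
\zeta=\min\{1,{\rm dist}(\cdot,\Omega_b)/\ell\},
$$
and define $\D$ by \eqref{D}. Each halo carries a fixed amount of $(1-\zeta)\chi*D(f)$, and contributes an area at most $C\ell^2$ to $\{\zeta<1\}$. Therefore
\begin{equation}\label{zeta}
|\nabla\zeta|\le1/\ell,\qquad[|\nabla\zeta|^2]\le C_\alpha\D+O(1),\qquad
[\mathbf 1_{\zeta<1}]\le C_\alpha\ell^2\D+O(1).
\end{equation}
It is essential that the second constant does not depend on $\ell$.

We denote by $\Err$ any term bounded by $o_{\delta\to0}(1)(\D+\mathcal S)+O(1)$, the preceding parameters being fixed. Since $\omega\le C\delta^2$, both $[\e^2]\le C\delta^2\mathcal S$ and $[\omega\mathbf 1_{\zeta<1}]$ are of this type. Lemma \ref{crude} and \eqref{sumr} give
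\begin{equation}\label{basic}
[\g^2]+[|\nabla Z|^2]\le C_0\D+\Err,\qquad[\zeta\rr^2]\le C\alpha^2\D+\Err .
\end{equation}

\step{2}{Gluing of the two entropies.} From \eqref{mac} we obtain the relative entropy identity
\begin{multline}\label{re}
\partial_t\eta(U|\bar U)+\partial_x\big\{q(U|\bar U)+(V-\bar V)\cdot(\Pi-\bar\Pi)\big\}\\
=(V-\bar V)_x\cdot(\Pi-\bar\Pi)-\bar V_x\cdot\F(U|\bar U)+\dot X\bar V_x\cdot Z+O(\delta\omega|Z|^2).
\end{multline}
On bad squares the first term on the right has no sign. To replace it there, introduce
$$
m=(m_0,m_1)(t,x)=\iint\chi(x-x')\,(1,\xi_1)\,H\big(f(t,x')\,\big|\,\M[U(t,x)]\big)\,d\xi dx' .
$$
Since $\log\M+1=V\cdot\varphi$, we have
$$
m_0=\chi*\int f\log f\,d\xi-\eta(U),\qquad m_1=\chi*\int\xi_1f\log f\,d\xi-q(U)-V\cdot\Pi .
$$
By \eqref{Hth} and \eqref{mac}, $\nabla\cdot m\le-\chi*D(f)-V_x\cdot\Pi$. Moreover $V_x\cdot\Pi=(V-\bar V)_x\cdot(\Pi-\bar\Pi)+O(\omega)$. Adding $\nabla\cdot((1-\zeta)m)$ to the left of \eqref{re} therefore turns it into an inequality, whose first term on the right is replaced by
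\begin{equation}\label{glue}
\zeta(V-\bar V)_x\cdot(\Pi-\bar\Pi)-(1-\zeta)\chi*D(f)-\nabla\zeta\cdot m+C\omega\mathbf 1_{\zeta<1}.
\end{equation}
We multiply this inequality by $a\psi^2$ and integrate.

\step{3}{Estimation on the microscopic terms.} We have $(V-\bar V)_x=\eta''(U)Z_x+O(\e)$ and $\Pi-\bar\Pi=-B(U)Z_x+O(\rr)$. By \eqref{basic} and $1\le a\le2$, the first two terms of \eqref{glue} contribute at most $-(1-C\alpha)\D+\Err$.

For the third term, use $H(f|\M)\le(f-\M)^2/\M$ for bounded $\xi$, and $H(f|\M)\le C\la\xi\ra^2|f-\M|$ for large $\xi$. For any $\alpha'>0$ this gives
$$
\int\la\xi\ra H(f|\M)d\xi\le\alpha'\|f-\M\|+C_{\alpha'}\|f-\M\|^2 .
$$
Hence $|m|\le C\alpha'\tilde\g+C_{\alpha'}(\tilde\g^2+\omega)$, where $\tilde\g^2=\int_{x-1}^{x+1}\g^2dx'$. By \eqref{zeta} and \eqref{basic},
$$
[|\nabla\zeta||m|]\le\big(C_\alpha\alpha'+C_{\alpha'}/\ell\big)\D+\Err .
$$
We choose $\alpha$ small, then $\alpha'$ small, and then $\ell$ large. The total contribution of \eqref{glue} is then at most $-(1-\kappa)\D+\Err$.

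The terms in which a derivative of $a$ or $\psi$ multiplies $(V-\bar V)\cdot(\Pi-\bar\Pi)$ or $(1-\zeta)m$ are of type $\Err$. This follows from $|a_x|=A\omega$, $\|\nabla\psi\|_{L^2}=O(1)$, \eqref{loc} and \eqref{zeta}.

\step{4}{Estimation on the hyperbolic terms.} We use
$$
q(U|\bar U)=\int_0^1\big(\eta'(\bar U+\tau Z)-\bar V\big)\cdot\F'(\bar U+\tau Z)Z\,d\tau ,
$$
together with $\lambda_1=O(\delta)$ and $\lambda_2\ge c$. Taylor's formula gives, for all $U\in\K$,
\begin{equation}\label{tay}
\begin{aligned}
-l_1\cdot\F(U|\bar U)&\le\frac\beta2w^2+C\big(|Z||Z^\perp|+|Z|^3+\delta|Z|^2\big),\\
-q(U|\bar U)&\le\frac\beta3w^3-c|Z^\perp|^2+C\big(|Z|^4+\delta|Z|^2\big).
\end{aligned}
\end{equation}
In the terms containing $\omega$ we may replace $\psi$ by $\psi_0$, since $\omega$ decays exponentially. Recall that $a_x=-A\omega$ and $a_t=A\omega\dot X$. We arrive at
\begin{align}
\mathcal I&:=-\iint a\big\{\eta(U|\bar U)\partial_t(\psi^2)+q(U|\bar U)\partial_x(\psi^2)\big\}dxdt\notag\\
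&\le-(1-\kappa)\D+\delta\int\psi_0^2\big(\mathcal P(Z)-\Gamma\Y(Z)^2\big)dt+\Err .\label{I}
\end{align}

\step{5}{The sharp diffusion coefficient.} Given $b_1>0$, choose $b_0>0$ and a Lipschitz function $0\le b\le1$ with
$$
b=1\ \text{on }[0,b_0],\qquad b=0\ \text{on }[b_1,\infty),\qquad|\tau b'(\tau)|\le\alpha .
$$
Put $\tilde\zeta=\zeta\,b(|Z|)$ and $\tilde w=\tilde\zeta w$. Then
\begin{equation}\label{wt}
\nabla\tilde w=\tilde\zeta\nabla w+O\big(\alpha|\nabla Z|+b_1|\nabla\zeta|\big).
\end{equation}
The matrix $\mu_{ij}=l_i\cdot B(U_l)r_j$ is symmetric and nonnegative, and $\mu_{11}=\mu$. Where $\tilde\zeta>0$ we have $|U-U_l|\le C(b_1+\delta)$. There, up to errors $O((b_1+\delta)|Z_x|^2+\rr|Z_x|)$,
$$
\bb\ge\mu w_x^2+2\sum_{j\ge2}\mu_{1j}w_xw_{jx},\qquad J(w,w_j)=(\lambda_1-\lambda_j)w_xw_{jx}.
$$
Multiply by $\tilde\zeta$, and use $\tilde\zeta^2\le\tilde\zeta\le\zeta$ and \eqref{wt}. We obtain
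$$
\mu\tilde w_x^2\le\zeta\bb+\sum_{j\ge2}\frac{2\mu_{1j}}{\lambda_j-\lambda_1}J(\tilde w,w_j)
+C(\alpha+b_1+\delta)|\nabla Z|^2+Cb_1|\nabla\zeta|^2+C\zeta\rr|Z_x| .
$$
The integrals of the Jacobians are of type $\Err$ by \eqref{jac}. We take $\alpha$ in Step 3 so small that $C\alpha\ll\kappa$ here as well, and then take $b_1$ small. By \eqref{zeta} and \eqref{basic},
\begin{equation}\label{sharp}
\mu[\tilde w_x^2]\le(1+\kappa)\D+\Err .
\end{equation}

\step{6}{The contraction estimate.} At each time apply Lemma \ref{poin} to $\psi_1Z$ and $\psi_1\tilde w$, with $\Omega=\{\zeta<1\}\cup\{\psi_1<1\}$. Multiply by $\delta\psi_0^2$ and integrate in time. The factor $\psi_1$ changes the averages $\la\cdot\ra$ by exponentially small amounts. It changes the Dirichlet integrals by at most a factor $1+\kappa$ and an error $O(1)$. By \eqref{sharp} and \eqref{basic},
\begin{align*}
\delta\int\psi_0^2\Big(\mathcal P+\kappa\beta\la|Z|^2\ra-\frac\Gamma2\Y^2\Big)dt
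&\le\big((1-5\kappa)(1+\kappa)^2+2c_0C_0\big)\D+\Err\\
&\le(1-2\kappa)\D+\Err .
\end{align*}
With \eqref{I} and \eqref{X} this gives $\mathcal I+\kappa\D+c\,\mathcal S\le\Err$, where $c$ depends on $\Gamma$. For small $\delta$ we conclude that
\begin{equation}\label{contr}
\mathcal I+c\,\mathcal S\le O(1).
\end{equation}

\step{7}{Conclusion.} Let $y(t,x)$ be the microscopic mass coordinate, and put $\gamma^\ve(\ve t)=\ve\la\chi*y(t,\cdot)\ra$. Then $\gamma^\ve(\ve t)=\ve y(t,X(t))+O(\ve/\delta)$. The mass flux of the profile is the constant $-\sigma>0$. Hence
$$
\dot\gamma^\ve-\sigma=\dot X\la\rho\ra-\la Z^m\ra ,
$$
where $\rho$ is the first component of $U$. It follows that
$$
|\dot\gamma^\ve-\sigma|^2\le C(\dot X^2+\la|Z|^2\ra),\qquad|\dot\gamma^\ve|\le C\Gamma A .
$$
By \eqref{Ylow} we also have, for $A$ large,
$$
\dot\gamma^\ve-\sigma\le C\Gamma\la|Z|^2\ra^{1/2}-c\Gamma A\la|Z|^2\ra\le C\Gamma/A\le|\sigma|/2 .
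$$
So a subsequence of $\gamma^\ve$ converges uniformly to a curve $\gamma$ with $\gamma(t_0)=y_0$ and $-\Lambda\le\dot\gamma\le\sigma/2$.

Given $\Phi$ as in \eqref{prod}, the function $\psi=\Phi(\ve t,\ve y(t,x))$ is admissible in Step 1 for small $\ve$. Multiply \eqref{contr} by $\ve$ and pass to macroscopic Lagrangian variables. Away from $\gamma$, the pair $(\bar U,a)$ converges to $(U_l,1+A\delta)$ on the left and to $(U_r,1)$ on the right. By \eqref{leq}, \eqref{ej} and weak lower semicontinuity, we obtain \eqref{prod} with
$$
a_l=(1+A\delta)\,\theta_r/\theta_l,\qquad a_r=1,\qquad P=-c\,\delta\,|\dot\gamma-\sigma|^2 .
$$
Finally $\varsigma\sim\delta$ and $\theta_r/\theta_l=1+O(\delta)$. If $k$ is a large constant and $\delta$ is small, the equation $a_l=e^{k\varsigma}$ determines a number $A\in[ck,Ck]$, which is admissible in all the steps above. This proves Proposition \ref{key}. \qed

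\section{Compactness of the acoustic variables}

We prove Theorem \ref{comp}. Besides the div-curl lemma \cite{Ta}, we use a restriction on Young measures obtained by integrating an entropy flux along a curve driven by the solution. Curves of this type serve as shifts in \cite{LV}.

\step{1}{Reduction.} Let $\nu_{t,x}$ be a Young measure of $U^\ve$, and let $\mathsf m$ be a weak limit of $D(f^\ve)/\ve$. Almost every point is a Lebesgue point of $\nu_{t,x}$ at which the ball of radius $r$ has $\mathsf m$-measure $o(r)$. Rescale around such a point and take a diagonal sequence. We may then assume, on a fixed square, that the Young measure is a constant $\nu$ and that $\ve^{-1}\iint D(f^\ve)\to0$. On the support of $\nu$, the variables $(s,u_2,u_3)$ take a single value $(\hat s,\hat u_2,\hat u_3)$. We must show that $\nu$ is a Dirac mass.

Section 5 applies with a constant Maxwellian in place of the profile, and with $\omega=0$ and $\zeta=0$. Let $U$ be the mollified moments. By Lemma \ref{crude}, $\iint\g^2=o(1/\ve)$ on a smaller square, in microscopic variables. For every smooth entropy pair $(\tilde\eta,\tilde q)$ of the Euler equations, convex or not, it follows that
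\begin{equation}\label{gen}
\partial_t\tilde\eta(U)+\partial_x\big(\tilde q(U)+\tilde\eta'(U)\cdot\Pi\big)=\tilde\eta''(U)U_x\cdot\Pi\to0\quad\text{in }L^1
\end{equation}
in macroscopic variables. By \eqref{loc}, we also have $\int\sup_x|\Pi|^2dt\to0$.

Let $\mathbb E$ be the expectation for the probability measure proportional to $\rho\,\nu$. The div-curl lemma for mass and momentum gives
\begin{equation}\label{tartar}
{\rm Var}(u_1)=-{\rm Cov}(v,p).
\end{equation}

\step{2}{A restriction on $\nu$.} Let $(\Psi,\Theta)$ be an entropy pair of \eqref{E}, that is, $\Psi_t+\Theta_y=0$ for smooth solutions. We claim that there is a state $U'$ with
\begin{equation}\label{touch}
|U'-U_*|\le\delta_1,\qquad\Psi(U')=\mathbb E\Psi,\qquad\Theta(U')\ge\mathbb E\Theta .
\end{equation}
We may assume $\mathbb E\Psi=\mathbb E\Theta=0$. Put $\tilde\eta=\rho\Psi$ and $\tilde q=\rho u_1\Psi+\Theta$. The $\nu$-mean of $\tilde\eta$ vanishes. By the div-curl lemma with the pair $(\rho,\rho u_1)$, so does the $\nu$-mean of $\tilde q$.If \eqref{touch} fails, then $\Theta-\Lambda_1\rho\Psi^2\le-c_1<0$ on $|U-U_*|\le\delta_1$ for some large $\Lambda_1$. On a short fixed time interval, solve
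$$
\dot X^\ve=(u_1+\Lambda_1\Psi)\big(U(t,X^\ve)\big).
$$
This is possible because $U$ is Lipschitz for each $\ve$. The flux of the field in \eqref{gen} through this curve is
$$
\Theta-\Lambda_1\rho\Psi^2+O(|\Pi|)\le-c_1+o(1)\qquad\text{in }L^1_t .
$$
On the other hand, the field is bounded and tends weakly to zero, and the curves converge uniformly along a subsequence. Integrate \eqref{gen} between the curve and a vertical line. Then average over the position of the line and over the initial and final times. This shows that the averaged flux through the curve tends to zero, a contradiction.

\step{3}{Choice of the entropy.} Let $\hat U$ be the state with $\hat v=\mathbb Ev$, $\hat u_1=\mathbb Eu_1$, and with the values $\hat s,\hat u_2,\hat u_3$ above. Let
$$
\Upsilon=(s-\hat s)^2+(u_2-\hat u_2)^2+(u_3-\hat u_3)^2 .
$$
On the surface $\Upsilon=0$ we have $p=p(v)$. Put
$$
\phi=v-\hat v,\qquad\varrho=u_1-\hat u_1,\qquad\hat c=\sqrt{-p'(\hat v)},\qquad\tau=3\hat c^3/p''(\hat v).
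$$
For every $n$, an entropy pair is given by $\Psi=\Psi_0+n\Upsilon$ and $\Theta$, where
$$
\Psi_0=e(U|\hat U)+\tau(\varrho-\hat c\phi),\qquad\Theta=j(U|\hat U)+\tau(p-\hat p+\hat c\varrho).
$$
With $y_\pm=\varrho\pm\hat c\phi$, on $\Upsilon=0$ and up to cubic terms,
\begin{equation}\label{quad}
\Theta-\hat c\Psi_0=-\frac{\hat c}2y_+^2+\frac32\hat c^3\phi^2
=\frac{\hat c}8\big(-y_+^2-6y_+y_-+3y_-^2\big).
\end{equation}
On this surface $|y_-|\le C(|\Psi_0|+y_+^2)$. So $\Theta\le\hat c\Psi_0+C\Psi_0^2$ there, if $\delta_1$ is small. In this step the constants depend only on $U_*$.

Apply \eqref{touch} and let $n\to\infty$. We obtain a state with $\Upsilon=0$, $\Psi_0\le\mathbb E\Psi_0$ and $\Theta\ge\mathbb E\Theta$. Hence
$$
\mathbb E\Theta\le\hat c\,\mathbb E\Psi_0+C(\mathbb E\Psi_0)^2 .
$$
Let $\mathcal V=\mathbb E(\phi^2+\varrho^2)$. Since $\mathbb E\Psi_0=O(\mathcal V)$, \eqref{quad} gives
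$$
3\hat c^2\,\mathbb E\phi^2\le\mathbb Ey_+^2+C\delta_1\mathcal V .
$$
By reflection the same holds with $y_-$. Averaging the two inequalities, we find
$$
2\hat c^2\,\mathbb E\phi^2\le\mathbb E\varrho^2+C\delta_1\mathcal V .
$$
But \eqref{tartar} says that $\mathbb E\varrho^2=\hat c^2\,\mathbb E\phi^2+O(\delta_1\mathcal V)$. Therefore $\mathcal V=0$ if $\delta_1$ is small.

So the Young measure of the original sequence is a Dirac mass almost everywhere. By \eqref{leq}, $f^\ve\to\M[U]$. The conservation laws and \eqref{Hth} pass to the limit, and Theorem \ref{comp} is proved. \qed

\appendix
\section{Appendix: Proof of Lemma \ref{point}}

We use a barrier argument of the kind found in \cite{Car,Ark,IMS}. Let $\mathsf w=\la\xi\ra^{-20}$, and let $f(\xi)$ satisfy the first two bounds in \eqref{H}. We claim that there is $N_0(K)$ such that
\begin{equation}\label{bar}
f\le N\mathsf w,\quad N\ge N_0\qquad\Longrightarrow\qquad Q_+(f,f)\le\tfrac12\nu(f)N\mathsf w .
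\end{equation}
The entropy bound prevents concentration, so $\nu(f)\ge c$. Also $\nu(f)\ge\pi(\rho|\xi|-K)$. Put $r=|\xi-\xi'|$ and $r_*=|\xi-\xi'_*|$. The measure on the pairs $(\xi',\xi_*')$ in \eqref{carl} is symmetric.

Consider first large $|\xi|$, and fix a small absolute constant $\alpha$. If $|\xi'|\le\alpha|\xi|$, the plane in \eqref{carl} has distance $d\ge\sqrt{1-\alpha^2}\,|\xi|$ from the origin. The integral of $\mathsf w$ over it is $\frac\pi9(1+d^2)^{-9}$. Thus the pairs with $\min(|\xi'|,|\xi'_*|)\le\alpha|\xi|$ contribute at most
$$
\frac{2\pi\rho N\,d^{-18}}{9(1-\alpha)|\xi|}\le\frac\pi4\rho|\xi|N\mathsf w .
$$
For the remaining pairs we may assume $r_*\le r$, at the cost of a factor two. They contribute at most
$$
2\pi N\mathsf w(\alpha\xi)\int_{|\xi'|>\alpha|\xi|}rf(\xi')\,d\xi'\le CN\mathsf w/|\xi| .
$$
This proves \eqref{bar} for $|\xi|\ge R_0(K)$.

Now let $|\xi|\le R_0$. By the same symmetry, the pairs with $\min(r,r_*)<r_0$ contribute at most $2\pi Nr_0\rho$. For the other pairs write $f=f_1+f_2$, with $f_1=\min(f,N_1\mathsf w)$. By \eqref{carl} they contribute at most
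$$
CN_1^2+CN\|f_2\|_{L^1}/r_0 .
$$
The energy and entropy bounds imply that $\|f_2\|_{L^1}\to0$ as $N_1\to\infty$, uniformly in $f$. Choosing $r_0$ small, then $N_1$ large, and then $N_0$ large proves \eqref{bar}.

Finally, let $N$ be the largest of $K$, $N_0$ and the supremum of $f^\ve/\mathsf w$ over $[0,T]\times\R\times\R^3$. It is finite by the definition of a solution. By \eqref{bar} and Duhamel's formula along characteristics, $f^\ve/\mathsf w$ is bounded by a convex combination of $K$ and $N/2$. Hence $N\le\max(K,N_0)$. \qed

\end{document}
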